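\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\mo}{\mathcal{MET}^{\,sec<0}}
\newcommand{\Mo}{\mathcal{M}^{\,sec<0}}
\newcommand{\To}{\mathcal{T}^{\,sec<0}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }

\begin{document}

\title{Homotopy in Every Degree for the Moduli Space of Negatively Curved Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Section 0. Introduction.}

For a closed smooth manifold $M$, let $\mo(M)$ be the space of Riemannian metrics of negative sectional curvature on $M$, with the smooth topology. Dividing by scalings and diffeomorphisms gives the {\it moduli space} $\Mo(M)$ and a quotient map
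$$\kappa:\mo(M)\longrightarrow\Mo(M).$$

Farrell and Ontaneda \cite{FO4} proved that $\pi_k(\kappa)$ and $H_k(\kappa)$ are non-zero when $M$ is a hyperbolic $n$-manifold with a suitable closed geodesic, in three cases: $k=0$, $n\geq10$; $k=1$, $n\geq12$; and
$$k=2p-4,\quad p\text{ an odd prime},\quad n\geq3k+8. \eqno(*)$$
They found such geodesics in finite covers of non-arithmetic manifolds. For a given $n$ this reaches only finitely many degrees.

We show that {\it every} closed hyperbolic manifold of dimension at least 6 has a single finite cover whose moduli space has non-trivial homotopy in {\it every} degree. In each dimension $n\geq9$ we also find a hyperbolic manifold for which no higher homotopy group of the moduli space is finitely generated.

\head{Remarks.}

\noindent{\bf 1.} Homotopy groups are based at the hyperbolic metric. Homology is reduced, and is integral unless coefficients are shown. We write $\Z_q=\Z/q\Z$.

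\noindent{\bf 2.} A map of sets of path components is called non-zero if it is not constant.

\medskip
Let $G$ be the finite isometry group of a closed hyperbolic manifold $M$. For an embedded closed geodesic $\gamma$ we write $\ell(\gamma)$ for its length, $\omega(\gamma)$ for the radius of its largest embedded tube, $G_\gamma$ for its stabilizer in $G$, and $o(\gamma)=|G_\gamma|$.

\head{Main Theorem.} {\it Let $n\geq6$ and $m\geq2$. There is an integer $q_0=q_0(n,m)$, and for each prime $q\geq q_0$ and each $\lambda>0$ a number $r=r(n,m,q,\lambda)$, with the following property. Let $M$ be a closed hyperbolic $n$-manifold and $\gamma$ an embedded closed geodesic with orientable normal bundle, $\ell(\gamma)\geq\lambda$ and $\omega(\gamma)\geq r$.
\begin{enumerate}
\item[(a)] $\Mo(M)$ has at least $m$ path components.
\item[(b)] Suppose $o(\gamma)$ is odd. Then $\pi_1(\kappa)\neq0$, the group $\pi_1(\Mo(M))$ needs at least $m$ generators, and $H_k(\kappa)\neq0$ for all $0\leq k\leq m$. If $(*)$ holds and $p$ does not divide $o(\gamma)$, then $\pi_k(\kappa)$ and $H_k(\kappa)$ are non-zero.
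\item[(c)] Suppose $G_\gamma$ is a non-trivial $q$-group acting freely on $\gamma$, and $\ell(\gamma)\geq\lambda\,o(\gamma)$. Then for every $k\geq2$ the group $\pi_k(\Mo(M))$ needs at least $m$ generators.
\end{enumerate}}

Parts (a) and (b) contain the Main Theorem of \cite{FO4}. Here $r$ depends only on a lower bound for the length. This allows us to use long geodesics, and so to include arithmetic manifolds.

\head{Theorem 1.} {\it Let $M$ be a closed hyperbolic manifold of dimension at least 3. For all but finitely many primes $q$ there is $\lambda>0$ such that, for every $r$, some orientable finite cover of $M$ contains an embedded closed geodesic $\gamma$ with $\omega(\gamma)\geq r$ that satisfies the hypotheses of (c).}

\medskip
Taking $q>\max(q_0,n)$ gives the following.

\head{Corollary.} {\it Let $M$ be a closed hyperbolic manifold of dimension $n\geq6$ and let $m\geq2$. Then $M$ has a finite cover $N$ such that
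$$\pi_k(\Mo(N))\ \text{ is non-trivial for every }\ k\geq0.$$
There are at least $m$ components, and each $\pi_k$ with $k\geq1$ needs at least $m$ generators. For this $N$, the map $H_k(\kappa)$ is non-zero for all $k\leq m$, and both $\pi_k(\kappa)$ and $H_k(\kappa)$ are non-zero for $k=0,1$ and for all $k$ satisfying $(*)$.}

\head{Addendum to the Corollary.} {\it Given $\epsilon>0$, the cover can be chosen so that the assertion about $\pi_k(\Mo(N))$, $k\geq2$, also holds for the moduli space of metrics with $-1-\epsilon<sec\leq-1$.}

\medskip
In the Corollary the cover grows with $m$. For some manifolds this is unnecessary.

\head{Theorem 2.} {\it For every $n\geq9$ there is a closed hyperbolic $n$-manifold $M$ such that, for every $k\geq2$, the group $\pi_k(\Mo(M))$ is not finitely generated and $H_k(\Mo(M);\Z_5)$ is infinite dimensional.}

\medskip
The {\it Teichm\"uller space} $\To(M)$ is the quotient of $\mo(M)$ by scalings and by the diffeomorphisms homotopic to the identity. By Mostow rigidity, $\Mo(M)=\To(M)/G$. The following comments place our results among earlier ones.

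\begin{enumerate}
\item[1.] Farrell and Ontaneda found infinitely generated homotopy groups of $\mo(M)$ in \cite{FO2}, but those classes vanish in $\To(M)$. Non-zero classes in $\To(M)$ appear in \cite{FO1,FO3}. Later work includes \cite{BFJ}, on the rational homotopy of $\mo(M)$, and \cite{FJi}, on nonpositively curved metrics on products with a torus. To our knowledge \cite{FO4} has remained the best result on $\Mo(M)$.

\item[2.] Regluing along a large hypersurface goes back to Farrell and Jones \cite{FJ}. The twisting of a tube and its detection at infinity are from \cite{FO3}, and summing an invariant over $G$ is from \cite{FO4}. The maps $\Phi_s$ below are the Frobenius maps studied by Bustamante and Randal-Williams \cite{BR}. Infinite families of exotic smooth actions are known in other settings; see \cite{Wg} and the work of Browder--Hsiang and Schultz cited there.

\item[3.] In \cite{FO4} the symmetries of $M$ are an obstacle. Here they produce the higher homotopy. The fixed set in $\To(M)$ of a cyclic group can have many components that are joined to each other outside the fixed set. These give maps from $\Mo(M)$ to suspensions of classifying spaces, which detect iterated Whitehead products.

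\item[4.] We do not settle the dimensions $n\leq5$, nor whether the finite cover is needed in the Corollary, nor whether $\pi_0$ can be infinite or $\pi_1$ infinitely generated. The classes in (c) are not claimed to lie in the image of $\pi_k(\kappa)$.
\end{enumerate}

Section 1 contains the geometric constructions. Section 2 deduces the Main Theorem from two topological statements, Propositions 2.1 and 2.2. Theorems 1 and 2 are proved in Sections 3 and 4, and the two propositions in Sections 5 and 6.

\section*{Section 1. Preliminaries.}

\subsection*{1.1. Fixed Points in Teichm\"uller Space.}

Write $T=\To(M)$. It is metrizable and has the homotopy type of a CW complex \cite[Section 4]{FO4}. A point of $T$ is a negatively curved manifold $(M',g')$, up to homothety, with a {\it marking}: a homotopy class of maps $M'\to M$ that contains a diffeomorphism. The group $G$ acts by composition with the marking.

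Let $P\subset G$. Since the isometry group of $g'$ injects into $Out(\pi_1M')$, a point of $T^P$ carries a unique isometric $P$-action for which the marking is equivariant up to homotopy. By Ebin's slice theorem \cite{E}, nearby points of $T^P$ are represented by metrics near $g'$ that are invariant under this same action. Such metrics are joined to $g'$ by segments. Hence:
\begin{enumerate}
\item[i.] The path components of $T^P$ are open in $T^P$.
\item[ii.] Two points of one path component are related by a $P$-equivariant diffeomorphism that respects the markings.
\end{enumerate}

\subsection*{1.2. Slowly Varying Metrics.}

\head{Lemma 1.2.1.} {\it Let $\cK$ be a compact set of metrics on a closed manifold. Let $h_t\in\cK$ be a smooth path whose first two $t$-derivatives have $C^1$-norm at most $\delta\leq1$, and consider $dt^2+e^{2t}h_t$.
\begin{enumerate}
\item[(i)] Its sectional curvatures tend uniformly to $-1$ as $\delta\to0$ and $t\to\infty$.
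\item[(ii)] If all metrics in $\cK$ are negatively curved and $\delta$ is small in terms of $\cK$, its sectional curvatures are negative for all $t\in\R$.
\end{enumerate}}

\head{Proof.} The shape operator of the slices is $I+O(\delta)$. Its $t$-derivative is $O(\delta)$ and its covariant derivative along the slices is $O(\delta e^{-t})$. Any plane has a basis $U$, $\cos\theta\,V+\sin\theta\,\partial_t$, with $U,V$ orthonormal and tangent to a slice. By the Gauss, Codazzi and Riccati equations its curvature is
$$-1+O(\delta)+z^2\,sec_{h_t}(U,V)+O(\delta z),\qquad z=e^{-t}|\cos\theta|.$$
This gives (i). In (ii) we have $sec_{h_t}\leq-c<0$, and $-cz^2+O(\delta z)\leq O(\delta^2)$ for all $z$. This proves the Lemma.

\subsection*{1.3. Twisting a Tube.}

Put $Y=\bS^1\times\bS^{n-2}$. Fix a disc $D^{n-2}\subset\bS^{n-2}$, and let $\cE$ be the group of diffeomorphisms of $Y$ supported in the interior of $\bS^1\times D^{n-2}$. Each $\varphi\in\cE$ has a unique lift to $\R\times\bS^{n-2}$ supported in $\R\times D^{n-2}$, which we also call $\varphi$. Lifting to the $s$-fold cover and rescaling the circle defines a homomorphism $\Phi_s:\cE\to\cE$, and $\Phi_s\Phi_{s'}=\Phi_{ss'}$.

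Let $M=\Ha^n/\Gamma$ and $\gamma$ be as in the Main Theorem. Put $P=1$ for parts (a) and (b), and $P=G_\gamma$ for part (c). Let $\hat\Gamma$ be the group of all lifts of elements of $P$. In either case the stabilizer in $\hat\Gamma$ of a line over $\gamma$ is an infinite cyclic group $\langle a\rangle$. The translation length $\ell_0$ of $a$ is at least $\lambda$, and $a$ preserves orientation (we take $q$ odd). The $r$-tube about this line has coordinates $(t,s,u)\in[0,r)\times\R\times\bS^{n-2}$ in which $a$ is $s\mapsto s+1$ and the metric is
$$dt^2+\ell_0^2\cosh^2t\;ds^2+\sinh^2t\;|du+\xi u\,ds|^2 .$$
Here $\xi$ is a skew matrix of operator norm at most $\pi$. We take $r>6$ and modify the tube in two steps.

\head{Step 1. Shortening.} Replace $\cosh t$ by a function $\nu$ with $\nu''>0$ that equals $(\lambda/\ell_0)\cosh t$ on $[0,r-2]$ and $\cosh t$ near $r$. Such a function exists because, for $0<c\leq1$,
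$$c\sinh(r-2)<\tfrac12\big(\cosh r-c\cosh(r-2)\big)<\sinh r .$$
The new metric $dt^2+g_t$ is a doubly warped product. Its curvature operator is diagonal, with entries $-\nu''/\nu$, $-(\nu'/\nu)\coth t$ and $-1$, so it is negatively curved. Linear interpolation between $\nu$ and $\cosh$ joins it to the hyperbolic metric through negatively curved metrics. For $t\leq r-2$ it does not depend on $\ell_0$.

\head{Step 2. Twisting.} Let $\varphi$ range over a compact family of diffeomorphisms of $\R\times\bS^{n-2}$ that are supported in $\R\times D^{n-2}$ and commute with a fixed power of $a$. Cut the tube at $t=r/3$, and glue the point $y$ of the inner side to the point $\varphi(y)$ of the outer side. For $r/3\leq t\leq2r/3$ use the metric
$$dt^2+(1-\chi(t))\,\varphi_*g_t+\chi(t)\,g_t ,$$
where $\chi$ rises from 0 to 1, is constant near the ends, and has derivatives $O(1/r)$. By Lemma 1.2.1(i) the curvature there is as close to $-1$ as we wish once $r$ is large. How large depends only on $n$, $\lambda$ and the family. Whenever we use a family, we assume $r$ this large.

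\medskip
If $\varphi$ commutes with $\Gamma\cap\langle a\rangle$, we can modify all the tubes $\Gamma$-equivariantly. This gives a closed negatively curved manifold $M_\varphi$ and a homotopy equivalence $M_\varphi\to M$ which is the identity outside the inner tube. Suppose the map induced by $\varphi$ on the boundary of the tube in $M$ is pseudoisotopic to the identity. Placing the pseudoisotopy on a collar gives a diffeomorphism in this homotopy class, so $M_\varphi\in T$. In the same way a family of pseudoisotopies gives a family in $\mo(M)$. If moreover $\varphi$ commutes with $a$, then $M_\varphi\in T^P$.

\subsection*{1.4. The Map at Infinity.}

Let $\bar L\subset TOP(Y)$ consist of the maps $(z,u)\mapsto(Cz,B(z)u)$ with $C\in O(2)$ and $B:\bS^1\to O(n-1)$. It has eight components. Let $L$ be the subgroup defined by $SO(2)$ and $SO(n-1)$, and let $X=TOP(Y)/\!/L$ be the homotopy quotient. For a map $\varphi:K\to TOP(Y)$ write $[\varphi]:K\to X$ for its projection.

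We recall the invariant of \cite[Section 2]{FO3}. Let $M'\in T^P$. The group $\hat\Gamma$ acts isometrically on the universal cover $\widetilde{M'}$, and the marking identifies its ideal boundary equivariantly with $\partial\Ha^n$. The manifold $\widetilde{M'}/\langle a\rangle$ has a unique simple closed geodesic. Its unit normal bundle is identified with $Y$, up to an element of $L$. The normal rays give a homeomorphism from this bundle to $(\partial\Ha^n\setminus Fix(a))/\langle a\rangle$, which our coordinates identify with $Y$. We obtain a map, well defined up to homotopy,
$$J:T^P\longrightarrow X .$$
The construction applies to any continuous family of Hadamard manifolds with isometric $\langle a\rangle$-actions, a uniform negative upper curvature bound, and uniform equivariant quasi-isometries to $\Ha^n$. It is continuous because rays vary continuously on compact sets and, by the Morse lemma, stay uniformly close to hyperbolic rays.

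\head{Lemma 1.4.1.} {\it Let $K$ be a finite complex and $\varphi:K\to\cE$. Suppose that, for some $j$, the map $\Phi_j\varphi$ is homotopic to the constant map at the identity. Suppose that twisting by $\varphi$ defines $\alpha:K\to T^P$. Let $f\in G$ normalize $P$. If $r$ is large in terms of $n$, $\lambda$ and $\varphi$, then:
\begin{enumerate}
\item[(i)] $J\alpha\simeq[\varphi]$.
\item[(ii)] If $f\notin G_\gamma$, then $Jf\alpha$ is homotopic to the constant map $[1]$.
\item[(iii)] If $f\in G_\gamma$, then $Jf\alpha\simeq[\bar f\varphi\bar f^{-1}]$, where $\bar f\in\bar L$ is induced by $f$.
\end{enumerate}}

\head{Proof.} The universal cover of a member of $f\alpha$ is $\Ha^n$ with the tubes over $f(\gamma)$ modified. The group $\langle a\rangle$ permutes these tubes freely, except for the tube about its own axis, which occurs exactly when $f\in G_\gamma$.

By hypothesis the lift of $\varphi$ can be deformed to the identity through diffeomorphisms of period $j$. Use this deformation to undo Step 2 in one tube of each free orbit, then undo Step 1, and transport the result by $\langle a\rangle$. The curvature stays below a negative constant. The metrics and gluing maps range over compact periodic families. So on the complement of the inner tubes, the distance function stays uniformly bi-Lipschitz to the hyperbolic path metric of that complement. The inner tubes have bounded radius, so we have uniform equivariant quasi-isometries to $\Ha^n$. The deformation therefore gives a homotopy of $Jf\alpha$.

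If $f\notin G_\gamma$ we end at $\Ha^n$, which proves (ii). If $f=1$, only the central tube remains modified. The metric has the form $dt^2+g'_t$ everywhere, so the normal rays are the $t$-lines, and the ray starting at $y$ ends at $\varphi(y)$. This proves (i). Applying the isometry $f$ to (i) gives (iii).

\section*{Section 2. Proof of the Main Theorem.}

Let $B_k\subset\pi_k(\cE)$ be the subgroup of classes that come from smooth pseudoisotopies of $\bS^1\times D^{n-2}$ relative to the boundary, and that are killed by $\Phi_j$ for all large $j$.

\head{Proposition 2.1.} {\it Let $n\geq6$.
\begin{enumerate}
\item[(i)] $B_0$ has infinite image in $\pi_0(TOP(Y))$.
\item[(ii)] $B_1$ has infinite image in $H_1(X;\Z_2)$.
\item[(iii)] If $(*)$ holds, some element of $B_k$ has image of order $p$ in $H_k(X)$.
\end{enumerate}}

The proof is in Section 5. For the next statement let $q$ be an odd prime. Let $\Theta$ be the graph with two vertices $0,1$ and $q$ edges between them. A non-trivial cyclic $q$-group acts on $\Theta$ through its quotient $\Z_q$, fixing the vertices and permuting the edges cyclically. It acts diagonally on $\Theta^m$.

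\head{Proposition 2.2.} {\it Let a finite group $G$ act on a metrizable space $T$. Let $P\subset G$ be a non-trivial cyclic $q$-group such that the path components of $T^P$ are open in $T^P$. Let $m\geq3$ and let $\beta:\Theta^m\to T$ be a $P$-map satisfying:
\begin{enumerate}
\item[$(\dagger)$] if $v,w\in\{0,1\}^m$, $v\neq0$, $f\in N_G(P)$, and $f\beta(w)$ lies in the path component of $\beta(v)$ in $T^P$, then $f\in P$ and $w=v$.
\end{enumerate}
Then for every $k\geq2$ the group $\pi_k(T/G,\beta(0))$ needs at least $\binom m2-2$ generators, and $\dim H_k(T/G;\Z_q)\geq\binom mk$.}

\medskip
The proof is in Section 6. All families of diffeomorphisms below are chosen independently of $M$, so $r$ depends only on $n,m,q,\lambda$.

\head{Proof of (a).} By Proposition 2.1(i) choose $\varphi_1,\dots,\varphi_m$ representing elements of $B_0$ that lie in distinct non-trivial double cosets of $\pi_0(\bar L)$ in $\pi_0(TOP(Y))$. By Lemma 1.4.1, for $i\neq j$ no element of $G$ takes $M_{\varphi_i}$ into the component of $M_{\varphi_j}$. The path components of $T/G$ are the $G$-orbits of those of $T$, so (a) follows.

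\head{Proof of (b).} Let $\varphi:K\to\cE$ be either a sphere representing an element of $B_k$, $k\geq1$, or a torus formed by the pointwise product of loops representing elements of $B_1$. Then $\varphi$ lifts to pseudoisotopies, so $\alpha:K\to T$ lifts to $\tilde\alpha:K\to\mo(M)$. The base point is joined to the hyperbolic metric as in Step 1.

Let $u\in H^k(X;R)$, with $R=\Z_2$ or $\Q/\Z$. Represent $J^*u$ by a map $e$ from $T$ to a topological abelian group $K(R,k)$. The sum $\sum_{f\in G}e\circ f$ is $G$-invariant and defines $\bar u\in H^k(\Mo(M);R)$. Since $o(\gamma)$ is odd, $\bar f$ lies in the identity component of $\bar L$ for every $f\in G_\gamma$. Lemma 1.4.1 gives
$$(\kappa\tilde\alpha)^*\bar u=o(\gamma)\,[\varphi]^*u .$$

By Proposition 2.1(ii) there are $y_1,\dots,y_m\in B_1$ and $u_1,\dots,u_m\in H^1(X;\Z_2)$ with $u_i(y_j)=\delta_{ij}$. The classes $\bar u_i$ define a map $\pi_1(\Mo(M))\to\Z_2^m$ that is already onto on the image of $\pi_1(\kappa)$. For $1\leq k\leq m$, the class $u_1\cup\dots\cup u_k$ is non-zero on the torus formed by $y_1,\dots,y_k$. Hence $H_k(\kappa)\neq0$. The case $k=0$ is (a).

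If $(*)$ holds, take the sphere given by Proposition 2.1(iii) and a class $u\in H^k(X;\Q/\Z)$ with value $1/p$ on it. Then $\bar u$ has the non-zero value $o(\gamma)/p$ on $\kappa\tilde\alpha$. This proves (b).

\head{Proof of (c).} We may assume $m\geq4$, so that $\binom m2-2\geq m$. By Proposition 2.1(i) we can choose, one after another, $\varphi_1,\dots,\varphi_m$ representing elements of $B_0$ so that the products
$$\varphi_v=\varphi_1^{v_1}\cdots\varphi_m^{v_m},\qquad v\in\{0,1\}^m,$$
lie in distinct components of $X$. Choose $q_0\geq3$ so that every $\Phi_q\varphi_i$ is isotopic to the identity in $\cE$ when $q\geq q_0$.

Let $P=G_\gamma$, a cyclic $q$-group generated by the image of $a$. The identity of $\R\times\bS^{n-2}$ is joined to $\varphi_i$ by a path of diffeomorphisms commuting with $a^q$. The ends of the path commute with $a$. So its $q$ conjugates under $\langle a\rangle$ form an equivariant map $\theta\mapsto\varphi_i^\theta$ on $\Theta$. For $\theta\in\Theta^m$ put $\varphi_\theta=\varphi_1^{\theta_1}\cdots\varphi_m^{\theta_m}$. As $q$ divides $o(\gamma)$, these maps and isotopies descend to the tube in $M$. Thus $\beta(\theta)=M_{\varphi_\theta}$ is a $P$-map $\Theta^m\to T$, and $\beta(0)$ is joined to the hyperbolic metric.

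Let $f,v,w$ be as in $(\dagger)$. By Lemma 1.4.1, $J\beta(v)$ lies in the component of $[\varphi_v]$, which is not that of $[1]$. Part (ii) of that lemma forces $f\in G_\gamma=P$. Then $f\beta(w)=\beta(w)$, and part (i) gives $w=v$. Proposition 2.2 now gives (c). This proves the Main Theorem.

\section*{Section 3. Proof of Theorem 1.}

Covolumes of lattices in $ISO(\Ha^n)$ are bounded below (Kazhdan--Margulis), so $\pi_1M$ lies in a maximal lattice $\Pi$. The normalizer of a lattice is a lattice. Hence, for every torsion-free normal subgroup $\Lambda$ of finite index in $\Pi$, the isometry group of $\Ha^n/\Lambda$ is $\Pi/\Lambda$.

The matrix entries of $\Pi\subset O(n,1)$ generate a finitely generated domain $R$. For all but finitely many primes $q$ there is a maximal ideal $\mathfrak m$ of $R$ containing $q$. Fix a normal subgroup $\Lambda_0$ of finite index in $\Pi$ that preserves orientation and lies in $\pi_1M$. Let $\Lambda_j$ be the kernel of $\Lambda_0\to GL_{n+1}(R/\mathfrak m^j)$. These subgroups are normal of finite index in $\Pi$, the quotients $\Lambda_1/\Lambda_j$ are $q$-groups, and $\bigcap\Lambda_j=1$ by Krull's theorem.

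By \cite[Theorem 3.1]{FO4}, every closed hyperbolic manifold of dimension at least 3 has a closed geodesic, possibly not simple, that is preserved by no non-trivial isometry. Applying this to $\Ha^n/\Lambda_1$ gives a line $A$ whose stabilizer in $\Pi$ is an infinite cyclic group $\langle a\rangle\subset\Lambda_1$. Let $\lambda$ be the translation length of $a$, and let $\gamma_j$ be the image of $A$ in $\Ha^n/\Lambda_j$.

Given $r$, the elements $x\in\Pi\setminus\langle a\rangle$ with $d(A,xA)\leq2r$ form finitely many double cosets $\langle a\rangle x\langle a\rangle$. If such a double coset meets $\Lambda_j$, then $[x,a]\in\Lambda_j$. But $[x,a]\neq1$, since $xA\neq A$. So for large $j$ the geodesic $\gamma_j$ is embedded and $\omega(\gamma_j)\geq r$. Its stabilizer is $\langle a\rangle\Lambda_j/\Lambda_j$. This is a $q$-group, non-trivial for large $j$, which acts freely on $\gamma_j$ with quotient of length $\lambda$. This proves Theorem 1.

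\head{Proof of the Addendum.} For these geodesics $\ell_0=\lambda$ in the proof of (c), so Step 1 can be omitted. For large $r$ the image of $\beta$ then consists, after scaling, of $\epsilon$-pinched metrics. Condition $(\dagger)$ passes to the subspace of $T$ that such metrics define, and Proposition 2.2 applies to it.

\section*{Section 4. Proof of Theorem 2.}

Write $n=d+2c$ with $d\in\{1,2\}$ and $c\geq4$. Let $P=\Z_5$ act by scalars on the unit sphere $S\subset\C^c$. We shall verify $(\dagger)$ on one manifold for all $m$.

\subsection*{4.1. A Loop of Equivariant Diffeomorphisms.}

We use the Atiyah--Singer invariant $\rho\in\C^{P\setminus\{1\}}$ of closed oriented free $P$-manifolds of odd dimension \cite[Section 14B]{W}. Under a free equivariant cobordism it changes by the $P$-signature of the cobordism. It is invariant under equivariant homeomorphisms and topological $h$-cobordisms.

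Let $\cG$ be the identity component of the group of $P$-equivariant diffeomorphisms of $S$. A loop in $\cG$ is a diffeomorphism of $\bS^1\times S$, and its mapping torus is an $S$-bundle over the 2-torus. We define $\rho$ of the loop to be $\rho$ of this mapping torus. An $S$-bundle over a 3-manifold has no middle-dimensional homology. So $\rho$ is a homomorphism on $\Omega^{SO}_2(B\cG)=\pi_1(\cG)$. Let $\bar\rho$ be its reduction modulo $\Q\cdot\rho(\pi_1U(c))$, a rational subspace of dimension at most one.

\head{Lemma 4.1.} {\it There is a loop $\phi$ in $\cG$ with $\bar\rho(\phi)\neq0$ that is null-homotopic in $DIFF(S)$.}

\head{Proof.} The multisignatures of the elements of $L^s_{2c+2}(\Z[P])$, restricted to $P\setminus\{1\}$, span a rational space of dimension two \cite[Section 13A]{W}. Pick an element whose multisignature is not in $\Q\cdot\rho(\pi_1U(c))$, and apply Wall realization to $(S/P)\times I^2$ relative to the boundary. By the $s$-cobordism theorem the result is the mapping cylinder of a diffeomorphism $\psi$ of $(S/P)\times I$ fixing the boundary. Identifying opposite sides of $I^2$ shows that the mapping torus of $\psi$ on $(S/P)\times\bS^1$ has, up to sign, this multisignature as its $\rho$-invariant.

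Write $C(\,\cdot\,)$ for the space of smooth pseudoisotopies. In the exact sequence
$$\pi_1DIFF(S/P)\longrightarrow\pi_0DIFF_\partial((S/P)\times I)\longrightarrow\pi_0C(S/P)$$
the last group is finite. Indeed, by \cite{HW} it is an extension of $Wh_2(P)$ by a quotient of $Wh_1^+(P;\Z_2)$, and both are finite. So a power of $\psi$ comes from a loop in $DIFF(S/P)$. A multiple of that loop lifts to $\phi_0\in\pi_1(\cG)$, and $\bar\rho(\phi_0)\neq0$.

We have $\pi_1DIFF(S)=\Z_2\oplus\pi_1DIFF_\partial(D^{2c-1})$, so in $DIFF(S)$ the loop $2\phi_0$ is homotopic to a loop $\delta$ supported in a disc. Placing $\delta$ in a $P$-orbit of disjoint discs gives $\delta'\in\pi_1(\cG)$, with image $5\delta$ in $\pi_1DIFF(S)$. The Alexander trick shows that $\rho(\delta')=0$. Take $\phi=10\phi_0-\delta'$. This proves the Lemma.

\medskip
A null-homotopy of $\phi$ and its $P$-conjugates give a $P$-map $\theta\mapsto\phi^\theta$ from $\Theta$ to the smooth loops in $DIFF(S)$ that equal the identity near their ends. Here $\phi^0$ is constant and $\phi^1=\phi$. Let $\cK\subset DIFF(S)$ be the compact set of all values of these loops.

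Consider a tube of radius $r$ about a point of $\Ha^{2c}$ if $d=1$, or about a line in $\Ha^{2c+1}$ if $d=2$. By Lemma 1.2.1(i) we can fix $r$ so that twisting its $S$-factor by any element of $\cK$, as in Step 2 of Section 1.3, keeps the curvature negative.

\subsection*{4.2. The Manifold.}

\head{Lemma 4.2.} {\it There are a closed hyperbolic $n$-manifold $M$ with an isometric $P$-action, a component $F$ of the fixed set, and a $P$-invariant, two-sided, embedded totally geodesic hypersurface $Z$, such that:
\begin{enumerate}
\item[(i)] $F$ is orientable of dimension $d$, and its flat normal $P$-bundle is $F\times\C^c$.
\item[(ii)] $F$ meets $Z$ orthogonally along a component $F'$ of $F\cap Z$ that does not separate $F$ and has an embedded tube of radius $r$ in $Z$.
\item[(iii)] Every isometry of $M$ that normalizes $P$ and preserves $F$ lies in $P$.
\end{enumerate}}

\head{Proof.} Let $\zeta=e^{2\pi i/5}$. Over $\Q(\sqrt5)$ consider the form
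$$-\sqrt5\,x_0^2+x_1^2+\dots+x_d^2+z_1\bar z_1+\dots+z_c\bar z_c,\qquad z_i\in\Q(\zeta).$$
It has signature $(n,1)$ and its conjugate is definite. Its integral isometries therefore give a cocompact arithmetic lattice of simplest type. The group $P$ acts on the $z_i$ and fixes $\tilde F=\Ha^d$. In a deep enough congruence subgroup, the stabilizer of $\tilde F$ is torsion-free, preserves orientation and acts trivially on the $z_i$. It is cocompact on $\tilde F$.

If $d=1$, let $e$ be the $x_1$ basis vector. If $d=2$, choose a non-separating simple closed geodesic in the quotient of $\tilde F$, and let $e$ be the fixed vector of the corresponding element of $SO(2,1)$. It can be taken rational over $\Q(\sqrt5)$. Let $\sigma$ be the reflection in $e^\perp$. The finite group $P\times\langle\sigma\rangle$ commensurates the lattice. Choose a subgroup $\Gamma_1$ of finite index in our congruence subgroup that is normalized by $P\times\langle\sigma\rangle$, contains no element taking $e$ to $-e$, and has injectivity radius greater than $2r$.

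The images $F$ of $\tilde F$ and $Z$ of $e^\perp$ are components of fixed sets, hence embedded, and $Z$ is two-sided. Let $F'$ be the image of $\tilde F\cap e^\perp$. If $d=2$ it covers a homologically non-trivial curve, so it does not separate $F$. If $x\in\Gamma_1$ and $d(\tilde F,x\tilde F)\leq2r$, then $[x,\zeta]\in\Gamma_1$ moves some point by at most $4r$. So $[x,\zeta]=1$ and $x\tilde F=\tilde F$. Thus (i) and (ii) hold. They persist for every $P$-invariant subgroup of finite index in $\Gamma_1$ that contains the stabilizer $\Gamma_F$ of $\tilde F$. We look for one satisfying (iii).

Put $\Sigma=\Gamma_F\times P$. It acts freely, properly and cocompactly on $\Omega=\partial\Ha^n\setminus\partial\tilde F$. Let $\mathcal N$ be the group of isometries of $\Ha^n$ normalizing both $\Gamma_F$ and $P$. Then $\mathcal N/\Sigma$ is a compact Lie group acting faithfully on $\Omega/\Sigma$. Choose a finite subset of $\Omega/\Sigma$ of even cardinality with trivial stabilizer. (Take at least four points with trivial pointwise stabilizer, and perturb them so that their mutual distances in an invariant metric are distinct.) Since a Lie group has no small subgroups, all closed sets sufficiently Hausdorff-close to this one have trivial stabilizer too.

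Choose small balls $B_i^\pm\subset\Omega$ about lifts of these points. Choose $x_i\in\Gamma_1$ taking the complement of $B_i^-$ into the interior of $B_i^+$. By Klein's combination theorem, $\Delta'=\langle\Sigma,x_1,x_2,\dots\rangle$ is convex cocompact. Its limit set meets each $B_i^\pm$, and the part of it in $\Omega$ lies in the $\Sigma$-translates of these balls. Hence no element of $\mathcal N\setminus\Sigma$ preserves the limit set. In particular, no such element normalizes the finite index subgroup $\Delta=\Delta'\cap\Gamma_1$.

Geometrically finite subgroups of cocompact arithmetic lattices of simplest type are separable \cite{BHW}. So $\Delta$ is the intersection of a decreasing sequence of finite index subgroups $\Lambda_j\subset\Gamma_1$, which we may take $P$-invariant. Suppose that each $\Lambda_j$ is normalized by some $f_j\in\mathcal N\setminus\Sigma$. After taking powers, multiplying by elements of $\Sigma$ and passing to a subsequence, we have $f_j\to f\in\mathcal N\setminus\Sigma$. For $y\in\Delta$ the sequences $f_j^{\pm1}yf_j^{\mp1}\in\Lambda_j$ converge in the discrete group $\Gamma_1$. They are eventually constant, so their limits lie in $\Delta$. Then $f$ normalizes $\Delta$, a contradiction.

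An isometry as in (iii) lifts to an element of $\mathcal N$. So (iii) holds for some $M=\Ha^n/\Lambda_j$. This proves the Lemma.

\subsection*{4.3. Inserting a Long Neck.}

The hypersurface $Z$ has a collar $Z\times[-\epsilon,\epsilon]$ with metric $dt^2+\cosh^2t\;g_Z$. We may replace it by $dt^2+\nu(t)^2g_Z$ on another interval, where $\nu>0$, $\nu''>0$, and $\nu$ has the same germs at the two ends as before. This warped product is negatively curved \cite{BO}. The space of such functions is connected: if we describe $\nu$ by giving $1/\nu''$ as a function of $\nu'$, it becomes a convex set.

For any $D>0$ there is such a $\nu$ that equals $e^t$ on an interval $[t_0,t_0+D]$. Indeed, take $t_0$ so negative that $e^{t_0+D}<\sinh\epsilon$. The required values and slopes at the two ends can then be reached by positive, strictly convex arcs, whose lengths we are free to choose.

Let $\psi=(\psi_\tau)_{\tau\in[0,1]}$ be a smooth loop with values in $\cK$, equal to the identity near its ends. Twisting the tube about $F'$ in $Z$ by $\psi_\tau$ gives negatively curved manifolds $Z_\tau$, which form a bundle over $[0,1]$ with $Z_0=Z_1=Z$. Trivialize it by the vector field that is $\partial_\tau+(1-\chi)\dot\psi_\tau\psi_\tau^{-1}$ on the shell of Step 2 and $\partial_\tau$ elsewhere. We get a path $h_\tau$ of negatively curved metrics on $Z$. Replace the part of the neck over $[t_0,t_0+D]$ by this bundle, with the metric
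$$dt^2+e^{2t}h_{(t-t_0)/D}.$$
Call the result $M_\psi$. By Lemma 1.2.1(ii), for any compact family of such loops, all the $M_\psi$ are negatively curved once $D$ is large. No increase of $r$ is needed. Coning $\psi_\tau$ over the normal discs gives a homeomorphism $k_\psi:M_\psi\to M$, which is a diffeomorphism off $F$. The construction is natural under conjugation of $\psi$ by $P$.

Given $m$ and $\theta\in\Theta^m$, let $\psi(\theta)$ be the concatenation, for $i=1,\dots,m$, of $2^{i-1}$ copies of $\phi^{\theta_i}$. Its values lie in $\cK$, whatever $m$ is. The manifolds $M_{\psi(\theta)}$ form a smooth bundle over the connected space $\Theta^m$, so each $k_{\psi(\theta)}$ is homotopic to a diffeomorphism. We obtain a $P$-map $\beta:\Theta^m\to T$, with $\beta(0)$ joined to the hyperbolic metric.

For a vertex $v$, abbreviate $M_v=M_{\psi(v)}$ and $k_v=k_{\psi(v)}$. The loop $\psi(v)$ lies in $\cG$ and represents $j(v)\phi$, where $j(v)=\sum2^{i-1}v_i$. In suitable equivariant tubular neighborhoods of $F$, the map $k_v$ is the fiberwise cone on a bundle map $\Psi_v$ of $F\times S$. Choose a simple closed curve $b\subset F$ crossing $F'$ once. Over $b$, the map $\Psi_v$ is a loop in the class $j(v)\phi$.

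\subsection*{4.4. Verification of $(\dagger)$.}

Let $f,v,w$ be as in $(\dagger)$. By Section 1.1 there is a diffeomorphism $\Xi:M_v\to M_w$ such that $u=f\,k_w\,\Xi\,k_v^{-1}$ is a $P$-equivariant homeomorphism of $M$ homotopic to the identity. Its lift $\tilde u$ at bounded distance from the identity commutes with $\pi_1M$. It also commutes with $P$, since the commutators are deck transformations of bounded displacement. So $u(F)=F$, and $u|_F$ is homotopic to the identity.

As $d\leq2$, the diffeomorphism $u|_F$ is isotopic to the identity. By the uniqueness of equivariant tubular neighborhoods we can change $\Xi$ by an equivariant isotopy so that, near $F$, the map $u$ is the cone on a bundle map $U$ of $F\times S$ covering the identity, of the following form:
$$U=B\,\Psi_v^{-1}\ \text{ if }f(F)\neq F,\qquad U=\Psi_w\,B\,\Psi_v^{-1}\ \text{ if }f(F)=F.$$
Here $B:F\to U(c)$. In the first case we have used that $k_w$ is smooth near $f^{-1}(F)$. In the second we have used that $f\in P$, by Lemma 4.2(iii).

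The map $\tilde u$ descends to $\Ha^n/\Gamma_F\cong F\times\C^c$ and extends by the identity over the copy of $F\times S$ at infinity. Removing a small tube about $F$ leaves an equivariant topological pseudoisotopy between $U$ and the identity. It gives an equivariant homeomorphism from the mapping torus of $U$ to $F\times S\times\bS^1$.

Let $E$ be the mapping torus of $U$ restricted to $b\times S$. If $d=1$, then $b=F$ and $\rho(E)=0$. If $d=2$, the homeomorphism preserves the subgroup $\pi_1F$ and the center $\Z$ of the fundamental group. Passing to the covers given by $\langle b\rangle\times\Z$, we get $E\times\R\cong b\times S\times\bS^1\times\R$. So $E$ is equivariantly $h$-cobordant to $b\times S\times\bS^1$, and again $\rho(E)=0$.

Since $\bar\rho$ is additive and vanishes on unitary loops, the first case gives $j(v)\bar\rho(\phi)=0$. This is impossible for $v\neq0$. So we are in the second case, where $f\in P$ and $j(w)=j(v)$, that is, $w=v$. Thus $(\dagger)$ holds for every $m$, and Proposition 2.2 proves Theorem 2.

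\section*{Section 5. Proof of Proposition 2.1.}

The groups $\pi_k(\cE)$ are abelian even for $k=0$, because supports can be made disjoint. We first show how to move a class into $B_k$.

\head{Lemma 5.1.} {\it Let $x\in\pi_k(\cE)$ come from $\pi_kC(\bS^1\times D^{n-2})$. For all large $s$, the class $y=(\Phi_s-s)(\Phi_s-1)x$ lies in $B_k$ and has the same image as $sx$ in $\pi_k(TOP(Y))$.}

\head{Proof.} Let $\varphi$ represent $x$. After shrinking its support in the disc direction, $\Phi_s\varphi$ is uniformly close to the identity for all large $s$. Since $TOP(Y)$ is locally contractible \cite{EK}, both $\Phi_sx$ and $\Phi_{s^2}x$ vanish in $\pi_k(TOP(Y))$. This gives the second assertion. Also $y$ comes from pseudoisotopies, since these lift to covers.

Conjugating the lift of $\varphi$ by the dilations of $\R$ with factors between 1 and $s$ deforms it to the lift of $\Phi_s\varphi$. So the lift of $\varphi'=(\Phi_s\varphi)\varphi^{-1}$ is isotopic to the identity, with support in $\R\times D^{n-2}$. Cutting off the generating vector fields gives a compactly supported family of isotopies from the identity to maps that agree with $\varphi'$ near $\{0\}\times D^{n-2}$. For all large $j$ their support embeds in $(\R/j\Z)\times D^{n-2}$. Hence $\Phi_j(\Phi_s-1)x$ is represented by a family that is the identity near a cross-section, and so is supported in a ball.

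On such a family $\Phi_s$ produces $s$ disjoint copies, each homotopic to the original. Therefore $\Phi_jy=(\Phi_s-s)\Phi_j(\Phi_s-1)x=0$. This proves the Lemma.

\head{Proof of (iii).} By \cite[Theorem C]{FO3}, some element of $\pi_kC(Y)$ has image of order $p$ in $H_k(X)$. The inclusion $\bS^1\times D^{n-2}\subset Y$ is $(n-2)$-connected, so it induces an isomorphism on stable pseudoisotopy groups in degree $k$. Under $(*)$ these agree with the unstable groups \cite{I}. So the element comes from $\bS^1\times D^{n-2}$. Apply Lemma 5.1 with $s\equiv1\pmod p$.

\medskip
For (i) and (ii) we must work below the stable range. Let $\mathbf S$ be the sphere spectrum, $\eta\in\pi_1\mathbf S$ the Hopf class, and $A(\bS^1)=K(\mathbf S[t^{\pm1}])$. We use the following known facts.
\begin{enumerate}
\item[1.] The smooth and topological stable pseudoisotopy spectra are $\Omega^2Wh^{Diff}$ and $\Omega^2Wh^{Top}$, and there are compatible maps $A\to Wh^{Diff}\to Wh^{Top}$ \cite{WJR,EL}. Their deloopings are given by bounded pseudoisotopies. Already before stabilization, $C(N\times D^2)\simeq\Omega^2C^b(N\times\R^2)$ \cite{WW}.

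\item[2.] For $n-1\geq5$ the map $\pi_0C(\bS^1\times D^{n-2})\to\pi_2Wh^{Diff}(\bS^1)$ is onto. This is the realization theorem of Hatcher and Wagoner \cite{HW}; see the introduction of \cite{S} for the range of dimensions.

\item[3.] $Wh^{Top}(\bS^1)$ is the cofiber of the assembly map $\bS^1_+\wedge A(pt)\to A(\bS^1)$. It splits as $N_+\vee N_-$, the reduced $K$-theories of $\mathbf S[t]$ and $\mathbf S[t^{-1}]$, and the canonical involution interchanges the two summands \cite{HK,V}. Its homotopy groups vanish below degree 2 (see \cite{H}).

\item[4.] Let $\widetilde{TOP}(Y)$ be the group of block homeomorphisms, and put $Q_k=\pi_{k+1}(\widetilde{TOP}(Y)/TOP(Y))$. The map $\pi_kC(Y)\to\pi_kTOP(Y)$ factors through $Q_k$. With no stable range assumption, there is a homomorphism $Q_k\to\pi_{k+2}(Wh^{Top}(Y)_{h\Z_2})$ that restricts on $\pi_kC(Y)$ to stabilization followed by projection \cite{WW}.

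\item[5.] By the surgery exact sequence \cite{W}, $\pi_i\widetilde{TOP}(Y)$ is finitely generated for $i=1,2$. Indeed, the $L$-groups of $\Z$, the groups of normal invariants, and the homotopy groups of the space of self-equivalences of $Y$ are finitely generated.
\end{enumerate}

Write $\cL$ for the free loop space. For $i\neq0$, compose the trace $A(\bS^1)\to\Sigma^\infty_+\cL\bS^1$ with the projection to the component of degree $i$, and then with evaluation to $\Sigma^\infty\bS^1$. This kills the assembly map, whose trace lies in the component of degree zero. We get homomorphisms
$$\tau_i:\pi_{k+2}Wh^{Top}(\bS^1)\longrightarrow\pi_{k+1}\mathbf S$$
that commute with multiplication by $\eta$. For $k=0,1$ the target is $\Z_2$, generated by $\eta^{k+1}$.

\head{Lemma 5.2.} {\it For $k=0,1$ and odd $j>0$ there is $c_{j,k}\in\pi_kC(\bS^1\times D^{n-2})$ whose stable class lies in $\pi_{k+2}N_+$ and satisfies $\tau_i(c_{j,k})=\delta_{ij}\,\eta^{k+1}$.}

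\head{Proof.} By the James construction, $\mathbf S[\Omega\bS^2]$ is the free associative ring spectrum on a class $e$ of degree 1. Map it to $\mathbf S[t]$ by $e\mapsto\eta t^j$. Let $x_j\in\pi_2A(\bS^1)$ be the image of the canonical class $\bS^2\to A(\bS^2)$. It projects into $\pi_2N_+$.

The trace of the canonical class is the sphere of constant loops in $\cL\bS^2$. Let $de$ be the class obtained from $e$ by rotating loops. Evaluation gives an isomorphism
$$\pi_2^s(\cL\bS^2,\Omega\bS^2)\cong H_2(\cL\bS^2,\Omega\bS^2)\cong H_2(\bS^2),$$
and takes both classes to generators. So they agree up to sign, modulo the image of $\pi_2\mathbf S[\Omega\bS^2]$. By naturality of the trace $K\to THH$, the trace of $x_j$ is $\eta\,d(t^j)$ modulo the image of $\pi_2\mathbf S[t^{\pm1}]$. That image comes from based loops and is killed by evaluation. The class $d(t^j)$ lies in the component of degree $j$, and evaluates to a map of degree $j$. Hence $\tau_i(x_j)=\delta_{ij}\,\eta$.

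By Fact 2, $x_j$ is represented by some $c_{j,0}$. By Fact 1 we may regard $c_{j,0}$ as an element of $\pi_2C^b(\bS^1\times D^{n-4}\times\R^2)$. Composing with the Hopf map $\bS^3\to\bS^2$ gives $c_{j,1}$, with stable class $\eta x_j$. This proves the Lemma.

\head{Proof of (i) and (ii).} Since $n-2\geq4$, the inclusion of $\bS^1\times D^{n-2}$ in $Y$ induces isomorphisms on $\pi_iWh^{Top}$ for $i\leq3$. By Fact 3 these groups are induced $\Z_2$-modules. The homotopy orbit spectral sequence then gives $\pi_i(Wh^{Top}(Y)_{h\Z_2})\cong\pi_iN_+$ for $i\leq3$. So by Fact 4 and Lemma 5.2, for $k=0,1$ there is a homomorphism from $Q_k$ to a $\Z_2$-vector space that takes the $c_{j,k}$ to independent vectors.

For $k=0$, the kernel of $Q_0\to\pi_0TOP(Y)$ is finitely generated by Fact 5, so it has finite image in this vector space. Hence, for any odd integers $s_j$, the classes $s_jc_{j,0}$ have infinitely many distinct images in $\pi_0TOP(Y)$. Lemma 5.1 gives (i).

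For $k=1$, the map $Q_1\to\pi_1TOP(Y)$ has finitely generated kernel and cokernel. The map $\pi_0L\to\pi_0TOP(Y)$ is injective, as the second Stiefel--Whitney class of the mapping torus shows. So $\pi_1X$ is the quotient of $\pi_1TOP(Y)$ by the image of the finitely generated group $\pi_1L$. It follows that $Q_1\otimes\Z_2\to H_1(X;\Z_2)$ has finite kernel. Thus the $c_{j,1}$ have infinitely many distinct images in $H_1(X;\Z_2)$, and Lemma 5.1 with $s$ odd gives (ii). This proves Proposition 2.1.

\section*{Section 6. Proof of Proposition 2.2.}

For $v\neq0$ let $C_v$ be the path component of $\beta(v)$ in $T^P$. It is open in $T^P$ and closed in $T$. By $(\dagger)$, an element $f\in N_G(P)$ takes $C_w$ to $C_v$ only if $f\in P$ and $w=v$.

\head{Claim 1.} {\it The closed sets $GC_v$ are pairwise disjoint.}

\head{Proof.} Suppose $x\in C_w$ and $fx\in C_v$. An element of the stabilizer $G_x$ that normalizes $P$ preserves $C_w$, so it lies in $P$. A self-normalizing $q$-subgroup is a Sylow subgroup. Therefore $P$ and $f^{-1}Pf$ are conjugate in $G_x$, and $fy\in N_G(P)$ for some $y\in G_x$. This element takes $C_w$ to $C_v$, so $w=v$. This proves the Claim.

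\medskip
Choose $P$-invariant open sets $U_v$ with $U_v\cap T^P=C_v$ and with the $GU_v$ pairwise disjoint. Let $E$ be the infinite join of copies of $\Z_q$, and let $\hat E$ be its unreduced suspension, with poles $0$ and $\infty$. The space $\hat E$ is contractible, $P$ acts on it through $\Z_q$, and $\hat E/P$ is the suspension of $B\Z_q$.

Every proper subgroup of $P$ acts trivially on $E$, so there is a $P$-map $T\setminus T^P\to E$. Take an invariant function $T\to[0,1]$ that is 0 near $C_v$ and 1 near $T\setminus U_v$. Together they give a $P$-map $s_v:T\to\hat E$ that takes $C_v$ to $0$ and $T\setminus U_v$ to $\infty$.

Fix $k\geq2$. Let $\iota:\hat E/P\to K(\Z_q,k)$ represent a generator of $H^k(\hat E/P;\Z_q)\cong H^{k-1}(B\Z_q;\Z_q)$. We take the target to be a topological abelian group, with $\iota(\infty)=0$. Define
$$\sigma_v:T/G\to K(\Z_q,k),\qquad\sigma_v(x)=\sum_{Pf\in P\backslash G}\iota\,s_v(fx).$$
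This map vanishes outside the image of $GU_v$.

The group $\Z_q$ acts freely on the cells of $\Theta^m$ other than the vertices. Since $\hat E$ is contractible, an equivariant map $\Theta^m\to\hat E$ is determined up to equivariant homotopy by its values at the vertices. Let $c_v$ be one that takes $v$ to $0$ and the other vertices to $\infty$.

\head{Claim 2.} {\it As maps on $\Theta^m/P$, we have $\sigma_v\beta\simeq\iota c_v$.}

\head{Proof.} Group the terms of $\sigma_v\beta$ by double cosets. The contribution of $PfP$ is the sum of the translates of $\iota s_vf\beta$ over $P/(P\cap f^{-1}Pf)$.

If $f\notin N_G(P)$, then $P\cap f^{-1}Pf$ is a proper subgroup of $P$ and acts trivially on $\Theta^m$. Take any null-homotopy of $s_vf\beta$ in $\hat E$. Composing with $\iota$ and summing its translates gives a $P$-invariant null-homotopy of the contribution.

If $f\in N_G(P)\setminus P$, there is a single term. The map $s_vf\beta$ is equivariant up to an automorphism of $P$, and by $(\dagger)$ it takes every vertex to $\infty$. So this term is invariantly null-homotopic too.

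Finally, $(\dagger)$ shows that $s_v\beta$ agrees with $c_v$ on vertices. This proves the Claim.

\medskip
Let $v$ have exactly $k$ entries equal to 1. Let $\Theta_v\cong\Theta^k$ be the subcomplex on which the other coordinates are 0. If $w\neq v$ also has $k$ entries equal to 1, then $w\notin\Theta_v$, so $\iota c_w$ is null-homotopic on $\Theta_v/P$.

The link of $v$ in $\Theta_v$ is the $k$-fold join $E_k\subset E$. So on $\Theta_v$ we can take $c_v$ to be the map that collapses the complement of the open star of $v$, with image the suspension of $E_k$. After dividing by $P$, this collapse is a bijection on $k$-cells. It is also a bijection on $k$-cycles, because the faces $\theta_i=0$ and $\theta_i=1$ impose the same equations on a $k$-chain. Since $E_k$ is $(k-2)$-connected, $H_{k-1}(E_k/P;\Z_q)$ maps onto $H_{k-1}(B\Z_q;\Z_q)$. Hence there is $z_v\in H_k(\Theta_v/P;\Z_q)$ on which $\iota c_v$ has value 1. By Claim 2,
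$$\langle\sigma_w,\beta_*z_v\rangle=\delta_{vw}.$$
This proves the assertion about homology.

Now take $k=2$ and put $\mu=\binom m2$. The complex $\Theta_v/P$ consists of $q$ squares with a common boundary. It is homotopy equivalent to a wedge of 2-spheres, so $z_v$ is represented by a sphere. The $\mu$ maps $\sigma_v$ have disjoint supports, so together they define a map
$$\sigma:T/G\longrightarrow W=\bigvee_{\mu}K(\Z_q,2).$$
We have just shown that $\pi_2(T/G,\beta(0))\to\pi_2(W)=\Z_q^\mu$ is onto. So all iterated Whitehead products of elements of $\pi_2(W)$ lie in the image of $\sigma_*$.

The algebra $H_*(\Omega W;\Z_q)$ is the free product of $\mu$ copies of $H_*(B\Z_q;\Z_q)$. Its $\mu$ generators of degree one have square zero, and the words in them with no two adjacent letters equal are linearly independent. By Samelson's theorem, the Hurewicz map $\pi_k(W)\to H_{k-1}(\Omega W;\Z_q)$ takes Whitehead products to graded commutators, up to sign.

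Fix two of these generators $x,y$, put $u=[x,y]=xy+yx$, and let $z$ be any other generator. For $j\geq0$, the commutator $(ad\,u)^j(z)$ has degree $2j+1$ and contains the word $(xy)^jz$ with coefficient 1. The commutator $(ad\,u)^j([x,z])$ has degree $2j+2$ and contains $(xy)^jxz$ with coefficient 1. Letting $z$ vary gives $\mu-2$ independent commutators in each positive degree.

Thus, for every $k\geq2$, the group $\pi_k(T/G,\beta(0))$ maps onto a $\Z_q$-vector space of dimension at least $\mu-2$. This proves Proposition 2.2.

\end{document}
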